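\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}
\title[Symplectic quadrics, cubics and the Lefschetz theorem]
{Symplectic quadrics, symplectic cubics and the Lefschetz hyperplane theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the degrees in which the Lefschetz hyperplane theorem holds for
all symplectic hypersurfaces of $\CP^n$, $n\ge 9$. Using pseudo-holomorphic
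lines, we show that it holds in degrees $1$ and $2$. It fails in every other
degree; in particular, symplectic cubics realize infinitely many homotopy
types.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about symplectic submanifolds is how much of the topology of
complex submanifolds they retain. The first case to consider is that of a
{\it symplectic hypersurface} of $\CP^n$, i.e.\ a closed submanifold $X$ of
real codimension $2$ on which the Fubini-Study form is non-degenerate. Such a
submanifold has a degree $d\ge 1$. One would like to know for which $d$ it
must be isotopic to a complex hypersurface, and to begin with, for which $d$
it must have the {\it Lefschetz property}
$$\pi_i(\CP^n,X)=0\quad\text{for all } i<n.$$

For $n=2$ the isotopy problem has been studied extensively by means of
pseudo-holomorphic curves. Gromov \cite{Gromov} solved it for lines and
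conics, and Siebert and Tian \cite{ST} up to degree $17$; see \cite{Nodal}
for recent work. In higher dimensions, Donaldson \cite{Donaldson} proved the
Lefschetz property for the hypersurfaces of large degree produced by his
construction. For arbitrary symplectic hypersurfaces of degree $d\le n$,
bounds on the order of the fundamental group are obtained in \cite{FOP}.

In other ambient manifolds there are results in the opposite direction.
Fintushel and Stern \cite{FS} and Smith \cite{Smith} obtained infinitely many
homologous non-isotopic symplectic curves by braiding parallel copies of a
curve of square zero. Auroux found disconnected symplectic curves in $T^4$
which are dual to a multiple of the symplectic class (see \cite{Giroux}), so
that even the weakest form of the Lefschetz theorem fails there.

Our main result locates the transition between these two types of behavior in
projective spaces of dimension at least $9$.

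\begin{theorem}\label{main}
{\rm (a)} If $d\le 2$ and $n\ge 4$, then every symplectic hypersurface of
degree $d$ in $\CP^n$ has the Lefschetz property. In particular it is simply
connected, and has the integral homology of a smooth complex hypersurface of
the same degree.

{\rm (b)} If $d\ge 3$ and $n\ge 9$, then there exist connected symplectic
hypersurfaces $X_k\subset\CP^n$ $(k\ge 0)$ of degree $d$ such that the map
$H_{n-2}(X_0,\Q)\to H_{n-2}(\CP^n,\Q)$ is not injective, and such that
$H_{n-2}(X_p,\Z)$ contains an element of order $p$ for every prime $p$ not
dividing $d$.
\end{theorem}

Since the homology of a closed manifold has torsion at only finitely many
primes, the hypersurfaces in (b) realize infinitely many homotopy types, and
therefore infinitely many isotopy classes.

Part (a) rests on the observation that a suitable equation $f$ of $X$ is a
polynomial along every pseudo-holomorphic line. For $d=2$ this is enough to
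make sense of the invariance of $f(v)+f(w)$ under rotations of the pair
$(v,w)$, which in turn forces the Milnor fiber of $f$ to have almost no
homology. For part (b) we start from a complex hypersurface which is singular
along a K3 surface, and smooth it using a symplectic curve in that surface.
The curves are obtained by braiding a variant of Auroux's example, and we
control their topology through the description of braiding as a Luttinger
surgery \cite{Luttinger} given by Auroux, Donaldson and Katzarkov \cite{ADK}.

Hyperplanes and quadrics are treated in \S 2. The braided curves are
constructed in \S 3, and the hypersurfaces $X_k$ in \S 4. Throughout, we write
$L=\mathcal{O}(1)$ and $h=c_1(L)$, and normalize the Fubini-Study form
$\omega$ so that $[\omega]=h$.

\section{Hyperplanes and quadrics}

\subsection{Pseudo-holomorphic lines}

Let $X\subset\CP^n$ be a symplectic hypersurface of degree $d$. It is
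connected, because two components would have positive degrees and hence would
intersect. Given an $\omega$-tame almost-complex structure $J$, we call a
$J$-holomorphic sphere of degree $1$ a {\it line}. We refer to \cite{MS} for
the standard transversality and compactness results.

\begin{lemma}\label{J}
There exist an $\omega$-tame almost-complex structure $J$ for which all lines
are regular, a connection $\nabla$ on $L$, and a smooth section $s$ of $L^d$
vanishing transversely with zero set $X$, such that $\nabla s$ is $J$-linear
at every point.
\end{lemma}

\proof
Choose a compatible almost-complex structure $J_X$ on $X$ for which all simple
spheres are regular. Equip the symplectic normal bundle $\rho:\nu\to X$ with a
compatible complex structure and a Hermitian connection. These data define an
almost-complex structure $J$ on the total space of $\nu$, equal to the lift of
$J_X$ on the horizontal subspaces. We identify a closed disk bundle
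$U\subset\nu$ with a neighborhood of $X$; if $U$ is small enough, $J$ is tamed
by $\omega$ on $U$.

Let $s$ be the tautological section of $\rho^*\nu$ over $U$, and $\nabla_0$
the pull-back connection. Then $\nabla_0s$ is the vertical projection, which
is $J$-linear. Using $s$ as a trivialization away from $X$, extend $\rho^*\nu$
and $s$ over $\CP^n$; the resulting line bundle is isomorphic to $L^d$. Let
$\nabla_1$ be the connection over $\CP^n-X$ for which $s$ is parallel, and let
$\chi$ be a function supported in $U$ and equal to $1$ near $X$. The
connection $\nabla=\chi\nabla_0+(1-\chi)\nabla_1$ is induced by a unique
connection on $L$, and $\nabla s=\chi\nabla_0s$ is $J$-linear however we
extend $J$ outside of $U$.

Lines are simple, so for a generic tame extension of $J$ those which are not
contained in $U$ are regular. A line $u$ contained in $U$ projects to a
$J_X$-holomorphic sphere $v$ of degree $1$. The linearized operator at $u$
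preserves the vertical subbundle $v^*\nu$, on which it is surjective because
$v^*\nu$ is a line bundle of degree $d>0$. On the quotient it induces the
linearized operator at $v$, which is surjective as well. Hence $u$ is regular.
\endproof

Since lines have minimal area, the space $\G$ of unparametrized lines is a
closed oriented manifold of dimension $4n-4$. Let $\U\to\G$ be the universal
line and $ev:\U\to\CP^n$ the evaluation map. The map
\begin{equation}\label{ev}
ev\times ev:\U\times_\G\U\longrightarrow\CP^n\times\CP^n
\end{equation}
has degree $1$, this being the Gromov-Witten invariant counting lines through
two points.

The complement of the zero section in $L^{-1}$ is $\C^{n+1}-\{0\}$. So $s$
defines a continuous function $f:\C^{n+1}\to\C$, smooth away from the origin,
such that $f(tv)=t^df(v)$ for all $t\in\C$.

\begin{proposition}\label{planes}
There exist a complex vector bundle $V\to\G$ of rank $2$, with
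$\mathbb{P}(V)=\U$, and a continuous map $e:V\to\C^{n+1}$ covering $ev$, such
that:
\begin{enumerate}
\item $e(tv)=t\,e(v)$ for all $t\in\C$;
\item $f\circ e$ is a homogeneous polynomial of degree $d$ on each fiber of $V$;
\item $E=e\times e:V\oplus V\to\C^{n+1}\times\C^{n+1}$ is a proper map of
degree $1$.
\end{enumerate}
\end{proposition}

\proof
For each line $u$, the connection makes $u^*L$ into a holomorphic line bundle
of degree $1$ on the sphere. The two-dimensional spaces $V_u=H^0(u^*L)^*$ form
a vector bundle over $\G$. Evaluation of sections identifies the domain of $u$
with $\mathbb{P}(V_u)$, and $u^*L^{-1}$ with the tautological bundle. The
bundle map $u^*L^{-1}\to L^{-1}$ therefore gives a map
$V_u-\{0\}\to\C^{n+1}-\{0\}$, which we extend by $e(0)=0$. This satisfies (1).
By Lemma \ref{J} the section $u^*s$ is holomorphic, which gives (2). Finally,
$E$ is proper because $\G$ is compact. Over pairs of non-zero vectors it is a
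map of principal $(\C^*)^2$-bundles covering (\ref{ev}), so it has degree $1$.
\endproof

\subsection{The Milnor fiber}

Let $F=f^{-1}(1)$, a $d$-fold cover of $\CP^n-X$.

\begin{proposition}\label{fiber}
If $d\le 2$, then the reduced cohomology of $F$ with coefficients in any field
has total dimension at most $1$, and is concentrated in degree $n$.
\end{proposition}

\proof
Let $O=\{\re f>0\}\subset\C^{n+1}$. By homogeneity $O$ is the product of $F$
with a half-plane, so $\mathcal{H}=H^*(\C^{n+1},O)$ is the reduced cohomology
of $F$, shifted by one. Consider also the open set
$$W=\{(v,w)\in\C^{n+1}\times\C^{n+1},\ \re f(v)+\re f(w)>0\}.$$

We first check the Thom-Sebastiani formula \cite{SebTh} in this setting. Let
$O_1=O\times\C^{n+1}$ and $O_2=\C^{n+1}\times O$, so that
$O_1\cap O_2\subset W\subset O_1\cup O_2$. Rescaling $w$ to zero retracts both
$O_1$ and $W\cap O_1$ onto $O\times\{0\}$, and similarly for $O_2$. By the
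Mayer-Vietoris sequence, the inclusion $W\subset O_1\cup O_2$ induces an
isomorphism on cohomology. The K\"unneth formula then gives
\begin{equation}\label{TS}
\tilde H^{*-1}(W)\cong H^*(\C^{2n+2},O_1\cup O_2)\cong
\mathcal{H}\otimes\mathcal{H}.
\end{equation}

Now consider the following homotopies of the identity map of $V\oplus V$:
\begin{align*}
(v,w)&\mapsto((1-t)v+tw,\ tv+(1-t)w), && 0\le t\le 1, && \text{if } d=1,\\
(v,w)&\mapsto(v\cos t+w\sin t,\ -v\sin t+w\cos t), && 0\le t\le\pi/2, &&
\text{if } d=2.
\end{align*}
Because $f\circ e$ is fiberwise linear in the first case and fiberwise
quadratic in the second, they preserve the function $f(e(v))+f(e(w))$, and
hence the open set $E^{-1}(W)$. Let $\iota$ be the identity of $\C^{n+1}$ if
$d=1$ and minus the identity if $d=2$, and set $\tau(v,w)=(w,\iota v)$. We
have shown that $E$ and $\tau\circ E$ are homotopic as maps from $E^{-1}(W)$
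to $W$.

A proper map of degree $1$ between oriented manifolds is injective on
cohomology. Therefore $\tau$ acts trivially on $H^*(W)$. In terms of
(\ref{TS}), this means that
$$a\otimes b=\pm\,\iota^*b\otimes a$$
for all homogeneous $a,b\in\mathcal{H}$. Any two non-zero homogeneous elements
are thus proportional, i.e.\ $\dim\mathcal{H}\le 1$.

It remains to determine the degree. On the unit sphere $S^{2n+1}$, zero is a
regular value of $\re f$: this follows from transversality at points where
$f=0$, and from homogeneity elsewhere. The sphere is thus divided into two
manifolds with boundary, each homotopy equivalent to $F$. Alexander duality
gives $\tilde H^j(F)\cong\tilde H_{2n-j}(F)$, so a non-zero class can only
occur for $j=n$.
\endproof

The use of an evaluation map of degree $1$ to control topology goes back to
the theorem of Eliashberg, Floer and McDuff on fillings of the sphere
\cite{McDuff}.

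\subsection{Proof of Theorem \ref{main}(a)}

Let $\Sigma=f^{-1}(0)\cap S^{2n+1}$. The map $f/|f|$ is a fibration of
$S^{2n+1}-\Sigma$ over the circle, with fiber $F$. By Proposition \ref{fiber},
the cohomology of $S^{2n+1}-\Sigma$ over any field vanishes above degree
$n+1$. By duality, $H_i(S^{2n+1},\Sigma)=0$ for $i<n$. The Gysin sequence
$$H_i(S^{2n+1},\Sigma)\longrightarrow H_i(\CP^n,X)\longrightarrow
H_{i-2}(\CP^n,X)$$
shows by induction that $H_i(\CP^n,X)=0$ for $i<n$, over any field and hence
over $\Z$. Together with Poincar\'e duality and the Euler characteristic,
which is given by the adjunction formula, this determines $H_*(X,\Z)$. In
particular, since $n\ge 4$, we have $H_1(X,\Z)=0$ and $H^2(X,\Z)=\Z h$. By
the relative Hurewicz theorem it only remains to prove that the group
$\Gamma=\pi_1(X)$ is trivial.

We first observe that the Chern numbers of $V$ are those of the tautological
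bundle over the Grassmannian of complex lines in $\CP^n$. Indeed, the Segre
class $s_j$ of $V$ is the push-forward of $ev^*h^{j+1}$ to $\G$, so
$s_n=s_{n+1}=0$. These are the defining relations of the cohomology ring of
the Grassmannian. The top degree part of that ring is generated by
$s_{n-1}^2$, and $\int_\G s_{n-1}^2$ is the degree of (\ref{ev}), which is $1$.

The polynomials $f\circ e$ form a section of $\mathrm{Sym}^dV^*$, which
vanishes exactly at the lines contained in $X$. The zero set of a small
generic perturbation of this section is a closed oriented manifold $\G'$
consisting of lines contained in $U$. Let $Z$ be the restriction of
$\U\times_\G\U$ to $\G'$, and let $\phi_1,\phi_2:Z\to X$ be the two evaluation
maps followed by the projection $U\to X$. For generic $x\in X$, the manifold
$Z_x=\phi_1^{-1}(x)$ has dimension $2(n-d)$, and
$$d\int_{Z_x}\phi_2^*h^{n-d}=\int_Z\phi_1^*h^{n-1}\,\phi_2^*h^{n-d}.$$
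The right-hand side is a Chern number of $V$, so it takes the same value as
for a complex hypersurface. In a complex hyperplane the lines through $x$
sweep out the whole hyperplane, while in a smooth complex quadric they sweep
out a hyperplane section. It follows that $\phi_{2*}[Z_x]$ is Poincar\'e dual
to $h^{d-1}$ in $X$.

The manifold $Z_x$ is an $S^2$-bundle with a section (the diagonal) which
$\phi_2$ maps to the point $x$. Hence each lift of $x$ to the universal cover
$\tilde X$ determines a lift of $\phi_2:Z_x\to X$. Any two lifts of $x$ are
joined by a path whose projection is transverse to $\phi_1$, and such a path
gives a cobordism between the corresponding lifts of $Z_x$. So they all
represent the same class $c\in H_{2(n-d)}(\tilde X,\Z)$, which is
$\Gamma$-invariant.

If $d=1$, we have factored a map of degree $1$ through $\tilde X$, so $\Gamma$
is trivial. If $d=2$, we compute intersection numbers in $\tilde X$ and obtain
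$$2=\phi_{2*}[Z_x]\cdot\phi_{2*}[Z_x]\cdot h^{n-3}
=\sum_{g\in\Gamma}c\cdot g_*c\cdot h^{n-3}.$$
All the terms of this sum are equal to the same integer, so $|\Gamma|\le 2$.
Since $H_1(X,\Z)=0$, the group $\Gamma$ is trivial. This proves Theorem
\ref{main}(a).

\section{Braided curves in a K3 surface}

\subsection{A disconnected curve}

Let $S=\{Q_1=Q_2=Q_3=0\}\subset\CP^5$ be a smooth complete intersection of
three quadrics. It is a K3 surface, on which $h$ is a primitive class of
square $8$. We describe $(S,\omega)$ in terms of the torus $T^4=\R^4/\Z^4$,
equipped with the symplectic form
$$\theta=2\,(dx_1\wedge dx_2+dx_3\wedge dx_4+dx_1\wedge dx_3+dx_4\wedge dx_2).$$
Choose a linear complex structure for which $\theta$ is the real part of a
holomorphic $2$-form, and let $S'$ be the Kummer surface obtained by resolving
$T^4/{\pm 1}$. The holomorphic $2$-form extends to $S'$ without zeros. Its
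real part is a symplectic form, which we still call $\theta$.

Set $a=1/10$ and $b=1/5$. In the spirit of Auroux's example \cite{Giroux},
consider the symplectic tori
\begin{align*}
\Theta_1&=\{x_3=x_4=a\}, & \Theta_2&=\{x_1=x_2=a\},\\
\Theta_3&=\{x_2=x_4=b\}, & \Theta_4&=\{x_1=x_3=b\}.
\end{align*}
They project to embedded tori in $S'$, for which we use the same notation. In
$S'$ the tori $\Theta_1$ and $\Theta_2$ meet transversely and positively in
two points, and so do $\Theta_3$ and $\Theta_4$. On the other hand,
$\Theta_1\cup\Theta_2$ is disjoint from $\Theta_3\cup\Theta_4$.

\begin{lemma}\label{kummer}
The class $\sum[\Theta_i]$ is Poincar\'e dual to $[\theta]$ in $S'$, and
$(S',\theta)$ is symplectomorphic to $(S,\omega)$.
\end{lemma}

\proof
The group $H_2(S',\Q)$ is spanned by the exceptional curves and by the images
of generic linear tori. Both classes vanish on the former. They agree on the
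latter, because $\sum[\Theta_i]$ is dual to $\theta/2$ in $T^4$ and
intersection numbers double in the quotient. Hence $[\theta]$ is integral, of
square $8$. It is primitive, because the image of $\{x_3=x_4=0\}$, closed up
near the exceptional curves, meets $\bigcup\Theta_i$ transversely in a single
point.

By Yau's theorem and hyperk\"ahler rotation, $\theta$ is a K\"ahler form for
another complex structure on $S'$. We obtain a K3 surface with a primitive
polarization of degree $8$. The moduli space of such surfaces is connected
(see \cite{Huybrechts}, Chapter 6), so the result follows from Moser's theorem.
\endproof

From now on we identify $S'$ with $S$, and fix $d\ge 3$. Let $U_+$ and $U_-$
be disjoint neighborhoods of $\Theta_1\cup\Theta_2$ and
$\Theta_3\cup\Theta_4$, each the union of two thin tubes, with corners
rounded. Replace each $\Theta_i$ with $d$ parallel copies inside its tube. All
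the double points are positive, so they can be smoothed symplectically (cf.\
\cite{Gompf}). This gives a smooth symplectic curve $B_0\subset U_+\cup U_-$,
dual to $dh$.

\subsection{The braiding construction}

The Lagrangian annulus
$$A=\{x_2=b,\ x_3=a,\ a\le x_4\le b\}$$
is embedded in $S$. It joins $\Theta_1$ to $\Theta_3$, and is otherwise
disjoint from the four tori. It has a neighborhood $S^1\times D^3$, with
coordinate $x_1$ on the first factor, in which $B_0$ is the product of $S^1$
with $2d$ straight segments. Set $t=x_2+x_3$. Since
$\theta(\partial/\partial x_1,\cdot)=2\,dt$, the product of $S^1$ with any arc
along which $dt>0$ is symplectic.

Choose a disk $D\subset D^3$ in the plane $t=a+b$, which meets exactly one of
the segments parallel to $\Theta_1$ and exactly $d-1$ of those parallel to
$\Theta_3$. We can arrange that its boundary $\gamma$ crosses $\partial U_+$
transversely in exactly two points, so that $D\cap U_+$ is a half-disk.

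\begin{definition}
$B_k$ is the curve obtained from $B_0$ by inserting $k$ full twists into the
$d$ segments passing through $D$, keeping them transverse to the level sets of
$t$, and taking the product with $S^1$.
\end{definition}

Each $B_k$ is a smooth symplectic curve in $(S,\omega)$, dual to $dh$. Let $T$
be the Lagrangian torus $S^1\times\gamma$, and $\mu$ its meridian. Twisting
$k$ times along $S^1\times D$ defines a diffeomorphism of the exterior of $T$,
which takes $B_0$ to $B_k$ and a curve of class $\mu\pm k\gamma$ to $\mu$.
Therefore $S-B_k$ is obtained from $S-B_0$ by removing a neighborhood of $T$
and gluing in $T^2\times D^2$ so as to kill $\mu\pm k\gamma$. This is the form
in which we use the relation between braiding and Luttinger surgery (compare
\S 3 of \cite{ADK}).

\subsection{Effect on the cyclic cover}

Let $\zeta=e^{2\pi i/d}$ and $\Lambda=\Z[1/d,\zeta]$. If $\lambda\ne 1$ is a
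$d$-th root of unity, then $1-\lambda$ divides $d$, so it is a unit in
$\Lambda$. A loop in $S-B_k$ bounds a disk in $S$, whose intersection number
$\ell$ with $B_k$ is well-defined modulo $d$. Let $\Lambda_\lambda$ be the
local system of rank one on $S-B_k$ with holonomy $\lambda^\ell$.

\begin{proposition}\label{torsion}
For every $d$-th root of unity $\lambda\ne 1$ and every $k\ge 0$, the module
$H_1(S-B_k,\Lambda_\lambda)$ has a direct summand isomorphic to
$\Lambda/k\Lambda$.
\end{proposition}

\proof
Inside $U_+\cup U_-$ the curve $B_0$ is homologous to $d\sum\Theta_i$. So the
local system on $S-B_0$ is trivial outside of the interior of $U_+\cup U_-$.
It is also trivial on $T$: the $S^1$ factor can be represented outside of
$U_+\cup U_-$, and $\gamma$ bounds the disk $D$, which meets $B_0$ in $d$
points of the same sign. Let $M$ be the exterior of $T$ in $S-B_0$. The twist
along $S^1\times D$ identifies the restrictions to $M$ of the local systems
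for $B_0$ and $B_k$, since both have holonomy $\lambda$ around the curve and
$1$ around $T$. By the above description,
$$H_1(S-B_k,\Lambda_\lambda)=
H_1(M,\Lambda_\lambda)/\langle[\mu]\pm k[\gamma]\rangle.$$

We claim that $[\mu]=0$ in $H_1(M,\Lambda_\lambda)$. Let $R$ be the torus in
which the boundary of the tube around $\Theta_1$ meets $\{x_1=1/2\}$. It lies
in $\partial U_+$, so the local system is trivial on $R$. It meets $T$ in two
points of opposite signs. An arc in $T$ and an arc in $R$ joining these points
together bound the half-disk $D\cap U_+$, which meets $B_0$ once. Hence the
boundary of $R\cap M$ is a unit multiple of $(1-\lambda)[\mu]$, and the claim
follows. In particular,
$H_1(M,\Lambda_\lambda)=H_1(S-B_0,\Lambda_\lambda)$.

Next, since the local system is trivial on the closed oriented hypersurface
$\partial U_+$, intersection with $\partial U_+$ defines a homomorphism
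$H_1(S-B_0,\Lambda_\lambda)\to\Lambda$. By the same calculation, it maps
$[\gamma]$ to a unit multiple of $1-\lambda$. So $[\gamma]$ generates a free
direct summand, and dividing by $k[\gamma]$ gives the result.
\endproof

\section{Hypersurfaces of degree at least three}

\subsection{A singular complex hypersurface}

Let $n\ge 9$, $m=n-5$ and $r=m+3=n-2$. Write $[x:y]$ for the points of
$\CP^n$, with $x\in\C^6$ and $y\in\C^m$. Then $S$ is the transverse zero set
of the holomorphic section
$$\sigma=(Q_1(x),Q_2(x),Q_3(x),y_1,\dots,y_m)$$
of the bundle $\mathcal{E}=(L^2)^{\oplus 3}\oplus L^{\oplus m}$. Give the
coordinates $(q_1,q_2,q_3,y_1,\dots,y_m)$ on $\C^r$ the weights
$(2,2,2,1,\dots,1)$. Every weighted homogeneous polynomial $\Phi$ of degree
$d$ on $\C^r$ defines a holomorphic section $P=\Phi(\sigma)$ of $L^d$.

\begin{lemma}\label{bertini}
For generic $\Phi$, the origin is the only critical point of $\Phi$, and $P$
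vanishes transversely outside of $S$.
\end{lemma}

\proof
The first condition is Zariski open. It is satisfied by
$\sum q_i^{d/2}+\sum y_j^d$ if $d$ is even, and by
$\sum_{i\le 3}y_iq_i^{(d-1)/2}+\sum y_j^d$ if $d$ is odd. By Bertini's
theorem, the second condition only needs to be checked on the base locus of
the linear system. For even $d$ the base locus is $S$. For odd $d$ it is
$\{y=0\}$. In that case $\Phi(q,0)$ vanishes identically, so the first
condition implies that $\partial\Phi/\partial y\,(q,0)\ne 0$ for $q\ne 0$.
Hence $\partial P/\partial y\ne 0$ on $\{y=0\}-S$.
\endproof

Fix such a $\Phi$, and let $F_\Phi=\{\Phi=\delta\}\cap\{|z|\le 1\}$ be its
Milnor fiber, for small $\delta>0$. It is homotopy equivalent to a wedge of
spheres of dimension $r-1$ \cite{Milnor}. The group $\Z/d$ acts on $F_\Phi$ by
weighted multiplication by $\zeta$.

\begin{lemma}\label{monodromy}
The action of $\Z/d$ is trivial on $H_*(\partial F_\Phi,\Z)$, and non-trivial
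on $H_{r-1}(F_\Phi,\Q)$.
\end{lemma}

\proof
The boundary is equivariantly diffeomorphic to the link
$\{\Phi=0\}\cap\{|z|=1\}$, on which the action extends to a circle action.
This gives the first statement. Since $d\ge 3$, the generator has no fixed
point in $F_\Phi$, so its trace on $H_{r-1}(F_\Phi,\Q)$ is $\pm 1$ by the
Lefschetz fixed point formula. By \cite{MO}, this space has dimension
$(\frac d2-1)^3(d-1)^m$, which is at least $2$ because $d\ge 3$ and $m\ge 4$.
\endproof

\subsection{The hypersurfaces $X_k$}

Since $B_k$ is dual to $dh$, it is the oriented transverse zero set of a
smooth section $g$ of $L^d$ over $S$. Let $\rho$ be the orthogonal projection
of a tubular neighborhood of $S$ onto $S$. Over this neighborhood, fix an
isomorphism $L\cong\rho^*(L_{|S})$ extending the identity of $L_{|S}$, and
extend $g$ to a smooth section over $\CP^n$ which equals $\rho^*g$ near $S$.
We define
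$$X_k=\{P=\epsilon g\},$$
where $\epsilon>0$ is small, depending on $k$.

\begin{proposition}\label{symp}
For $\epsilon$ small enough, $X_k$ is a smooth symplectic hypersurface of
degree $d$.
\end{proposition}

\proof
For a real linear map $\eta$ from a Hermitian vector space to $\C$, set
$\Delta(\eta)=|\eta^{1,0}|^2-|\eta^{0,1}|^2$. Then $\Delta(\eta)>0$ if and
only if $\eta$ is surjective and its kernel is symplectic, with the symplectic
orientation agreeing with the one induced by $\eta$ (cf.\ \S 1 of
\cite{Donaldson}). Moreover, $\Delta$ is additive with respect to orthogonal
decompositions into complex subspaces.

We show that $\Delta(dP-\epsilon\,dg)>0$ along $X_k$ for small $\epsilon$.
Otherwise there are sequences $\epsilon_j\to 0$ and $z_j\to z$ such that
$P(z_j)=\epsilon_jg(z_j)$ and the inequality fails at $z_j$. We have $P(z)=0$,
so Lemma \ref{bertini} implies that $z\in S$. Work in a holomorphic
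trivialization of $L$ near $z$. There $\sigma$ is a submersion to $\C^r$, and
$dP=d\Phi\circ d\sigma$. After passing to a subsequence,
$$\frac{dP(z_j)-\epsilon_j\,dg(z_j)}{|dP(z_j)|+\epsilon_j}\longrightarrow
\eta=\xi-\beta\,dg(z),$$
where $\xi$ is complex linear and vanishes on $T_zS$, $\beta\ge 0$, and
$|\xi|+\beta=1$. By assumption $\Delta(\eta)\le 0$.

Euler's identity gives $|P|\le C|\sigma|\,|dP|$ near $z$. If $g(z)\ne 0$, this
implies that $\epsilon_j/|dP(z_j)|\to 0$. Then $\beta=0$ and $\Delta(\eta)>0$,
a contradiction. If $g(z)=0$, then $z\in B_k$, and $dg(z)$ vanishes on the
orthogonal complement of $T_zS$. Hence
$$\Delta(\eta)=|\xi|^2+\beta^2\,\Delta(dg_{|T_zS}),$$
which is positive because $B_k$ is symplectic. This is again a contradiction.
\endproof

As noted in \S 2.1, $X_k$ is automatically connected.

\subsection{Proof of Theorem \ref{main}(b)}

The isomorphism $L\cong\rho^*(L_{|S})$ allows us to view $\sigma$ as a
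diffeomorphism from a neighborhood of $S$ in $\CP^n$ to a neighborhood of the
zero section in $\mathcal{E}_{|S}$. In these coordinates, the part of $X_k$
lying over $x\in S$ is given by the equation $\Phi(v)=\epsilon g(x)$,
$v\in\mathcal{E}_x$.

Let $S^*$ be the complement of an open tubular neighborhood of $B_k$ in $S$,
and consider the cyclic cover
$$Y=\{(x,t),\ x\in S^*,\ t\in L_x,\ \delta\,t^d=\epsilon g(x)\}.$$
Its monodromy around each meridian of $B_k$ is multiplication by $\zeta$. The
map $(x,t;q,y)\mapsto(t^2q,ty)\in\mathcal{E}_x$ is invariant under the free
action of $\Z/d$ on $Y\times F_\Phi$ whose generator acts by $\zeta$ on the
first factor and by $\zeta^{-1}$ on the second. For small $\epsilon$, it
therefore embeds
$$N=(Y\times F_\Phi)/(\Z/d)$$
in $X_k$, as a compact submanifold of codimension zero.

We use homology with coefficients in $\Lambda$, over which every
representation of $\Z/d$ is the direct sum of its eigenspaces. The chain
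complex of $N$ is then equivalent to
$\bigoplus_\lambda C_*(Y)_\lambda\otimes C_*(F_\Phi)_\lambda$, where $\lambda$
runs over the $d$-th roots of unity. There is a similar decomposition for
$(N,\partial N)$.

By Lemma \ref{monodromy} we can choose $\lambda\ne 1$ such that the projective
module $H_{r-1}(F_\Phi)_\lambda$ is non-zero, and we have
$H_*(\partial F_\Phi)_\lambda=0$. We also have $H_*(\partial Y)_\lambda=0$,
because $\partial Y$ is a circle bundle over $B_k$ on which the deck group
acts by rotating the fibers. Consequently the natural map
$$C_*(Y)_\lambda\otimes C_*(F_\Phi)_\lambda\longrightarrow
C_*(Y,\partial Y)_\lambda\otimes C_*(F_\Phi,\partial F_\Phi)_\lambda$$
is an isomorphism on homology. In particular, the direct summand
$$K=H_1(Y)_\lambda\otimes H_{r-1}(F_\Phi)_\lambda\subset H_{n-2}(N,\Lambda)$$
injects into $H_{n-2}(N,\partial N,\Lambda)$. This map factors through
$H_{n-2}(X_k,\Lambda)$, so $K$ is a submodule of
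$H_{n-2}(X_k,\Lambda)=H_{n-2}(X_k,\Z)\otimes\Lambda$.

Since $S$ is simply connected, $H_1(S^*,\Z)$ is generated by meridians. Hence
$H_1(Y)_\lambda$ is the first homology of $S-B_k$ with coefficients in
$\Lambda_{\lambda^{\pm 1}}$. By Proposition \ref{torsion}, $K$ contains
$(\Lambda/k\Lambda)\otimes H_{r-1}(F_\Phi)_\lambda$.

If $k=p$ is a prime not dividing $d$, then $p$ is not a unit in $\Lambda$, so
this module is non-zero and annihilated by $p$. As $\Lambda$ is flat over
$\Z$, the group $H_{n-2}(X_p,\Z)$ contains an element of order $p$.

If $k=0$, the module has positive rank, so the map
$H_{n-2}(N,\Q)\to H_{n-2}(X_0,\Q)$ is non-zero. The section $g$ trivializes
$L^d$ over $N$, so $h$ vanishes in $H^2(N,\Q)$, and the image of this map lies
in the kernel of $H_{n-2}(X_0,\Q)\to H_{n-2}(\CP^n,\Q)$. This completes the
proof of Theorem \ref{main}.

\begin{remark}\rm
A symplectic cubic of real dimension $2l$ satisfies $c_1=(l-1)[\omega]$, with
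$[\omega]$ integral. K\"ahler manifolds with this property are the del Pezzo
manifolds classified by Fujita \cite{Fujita}, and they form finitely many
families in each dimension. Theorem \ref{main}(b) shows that there is no such
finiteness in the symplectic category when $l\ge 8$, even if
$[\omega]^l=3$. Non-K\"ahler monotone symplectic manifolds of a different
nature, with infinite fundamental groups, are described by Fine and Panov
\cite{FP}.
\end{remark}

\begin{remark}\rm
The assumption $n\ge 9$ was only used to find a polynomial $\Phi$ with an
isolated singularity and non-trivial monodromy. The proof of (b) therefore
also applies when $d\ge 4$ is even and $n\ge 5$, and when $d\ge 5$ is odd and
$n\ge 8$. We do not determine the smallest dimension in which the Lefschetz
property fails for a given degree. Also, (a) is a statement about homotopy
groups: it does not assert that symplectic hyperplanes and quadrics are
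isotopic to complex ones.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADK} D. Auroux, S.\,K. Donaldson, L. Katzarkov,
{\it Luttinger surgery along Lagrangian tori and non-isotopy for singular
symplectic plane curves}, Math. Ann. {\bf 326} (2003), 185--203.

\bibitem{Donaldson} S.\,K. Donaldson,
{\it Symplectic submanifolds and almost-complex geometry},
J. Differential Geom. {\bf 44} (1996), 666--705.

\bibitem{FP} J. Fine, D. Panov,
{\it Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical
bundle}, Geom. Topol. {\bf 14} (2010), 1723--1763.

\bibitem{FS} R. Fintushel, R. Stern,
{\it Symplectic surfaces in a given homology class},
J. Differential Geom. {\bf 52} (1999), 203--222.

\bibitem{Fujita} T. Fujita,
{\it Classification theories of polarized varieties},
London Math. Soc. Lecture Note Ser. {\bf 155}, Cambridge Univ. Press, 1990.

\bibitem{Giroux} E. Giroux,
{\it Remarks on Donaldson's symplectic submanifolds},
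Pure Appl. Math. Q. {\bf 13} (2017), 369--388.

\bibitem{Gompf} R.\,E. Gompf,
{\it A new construction of symplectic manifolds},
Ann. of Math. {\bf 142} (1995), 527--595.

\bibitem{Gromov} M. Gromov,
{\it Pseudo holomorphic curves in symplectic manifolds},
Invent. Math. {\bf 82} (1985), 307--347.

\bibitem{Huybrechts} D. Huybrechts,
{\it Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem{Luttinger} K.\,M. Luttinger,
{\it Lagrangian tori in $\R^4$},
J. Differential Geom. {\bf 42} (1995), 220--228.

\bibitem{McDuff} D. McDuff,
{\it Symplectic manifolds with contact type boundaries},
Invent. Math. {\bf 103} (1991), 651--671.

\bibitem{MS} D. McDuff, D. Salamon,
{\it $J$-holomorphic curves and symplectic topology}, 2nd ed.,
Amer. Math. Soc. Colloq. Publ. {\bf 52}, 2012.

\bibitem{Milnor} J. Milnor,
{\it Singular points of complex hypersurfaces},
Ann. of Math. Studies {\bf 61}, Princeton Univ. Press, 1968.

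\bibitem{MO} J. Milnor, P. Orlik,
{\it Isolated singularities defined by weighted homogeneous polynomials},
Topology {\bf 9} (1970), 385--393.

\bibitem{SebTh} M. Sebastiani, R. Thom,
{\it Un r\'esultat sur la monodromie},
Invent. Math. {\bf 13} (1971), 90--96.

\bibitem{ST} B. Siebert, G. Tian,
{\it On the holomorphicity of genus two Lefschetz fibrations},
Ann. of Math. {\bf 161} (2005), 959--1020.

\bibitem{Smith} I. Smith,
{\it Symplectic submanifolds from surface fibrations},
Pacific J. Math. {\bf 198} (2001), 197--205.

\bibitem{FOP}
{\it FOP invariants, symplectic rational connectedness and the order of the
fundamental group}, preprint, arXiv:2612.31777.

\bibitem{Nodal}
{\it Symplectic isotopy of nodal plane curves and fillings of transverse
links}, preprint, arXiv:2612.45384.

\end{thebibliography}

\end{document}
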